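\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{hidelinks}
\usepackage[margin=1.15in]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Nb}{\mathcal N_\beta}
\newcommand{\cl}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The conformal Payne--P\'olya--Weinberger problem]{The sharp Payne--P\'olya--Weinberger inequality for all eigenvalues of the conformal Laplacian}
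\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the eigenvalues of the conformal Laplacian of any conformally round metric on $\Sp^n$ satisfy $\lambda_{k+1}/\lambda_k\le\frac{n+2}{n-2}$, and that this constant is optimal for every $k$. In an arbitrary conformal class with positive Yamabe constant, the best constant for the $k$-th ratio converges to $\frac{n+2}{n-2}$ as $k\to\infty$. Both results extend to all subcritical GJMS operators. We also show that the inequality for $k=1$ characterizes the round conformal class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Consecutive eigenvalues of the conformal Laplacian}

Throughout the paper, $(M^n,g)$ is a closed connected Riemannian manifold with $n\ge3$, and $g_0$ is the metric of the unit sphere. We consider the conformal Laplacian
\[
L_g=\Delta_g+c_nS_g,\qquad c_n=\frac{n-2}{4(n-1)},
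\]
where $\Delta_g\ge0$ and $S_g$ is the scalar curvature. We normalize the Yamabe constant by
\[
Y(M,[g])=\inf_{u\ne0}\frac{\int_MuL_gu\,dv_g}{\|u\|^2_{L^{2n/(n-2)}}}.
\]
When it is positive, the eigenvalues of $L_g$, counted with multiplicity, are
\[
0<\lambda_1(M,L_g)<\lambda_2(M,L_g)\le\cdots.
\]

At fixed volume these eigenvalues are unbounded in every conformal class, by a theorem of Ammann and Jammes \cite{AJ}. Most of the literature therefore deals with their minimization \cite{AH,HPP,HPP2}. Eddaoudi \cite{Edd26} recently proposed to study instead the ratio
\[
\mathcal R_2(g)=\frac{\lambda_2(M,L_g)}{\lambda_1(M,L_g)}.
\]
He characterized its Clarke critical metrics, under arbitrary variations of $g$, by a harmonic--Einstein system. He also showed that every critical value is at least $\frac{n+2}{n-2}=\mathcal R_2(g_0)$.

The model for this functional is the problem of Payne, P\'olya and Weinberger \cite{PPW}. They conjectured that \emph{every} ratio $\lambda_{k+1}/\lambda_k$ of consecutive Dirichlet eigenvalues of a Euclidean domain is at most the first ratio of the ball. Their method gives the nonsharp bound $1+4/n$, see Thompson \cite{Tho}. The conjecture was proved for $k\le3$ by Ashbaugh and Benguria \cite{AB92,AB93}, for $k=4$ by Song and Zhang \cite{SZ}, and for all $k$ in the plane by Huang, Song, Zhou and Zou \cite{HSZZ}.

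Less is known on closed manifolds. The inequalities of El Soufi, Harrell and Ilias \cite{EHI} hold for all $k$, but they involve the mean curvature of an isometric immersion. Eddaoudi \cite{Edd25} states intrinsic inequalities for the Laplace--Beltrami operator at even indices, and points out that his method does not reach the odd ones. For the conformal Laplacian, the bound $\mathcal R_2\le\frac{n+2}{n-2}$ on the round conformal class follows from Hersch's argument \cite{Her}. It is implicit in the proof of the sharp Sobolev inequality by Frank and Lieb \cite{FL}; see Case \cite{Case} for higher-order operators.

In this paper we treat all indices and all dimensions. The quantities to be determined are the conformal invariants
\[
\Theta_k(M,[g])=\sup_{\hat g\in[g]}\frac{\lambda_{k+1}(M,L_{\hat g})}{\lambda_k(M,L_{\hat g})},\qquad k\ge1.
\]

\subsection{Main results}

Our first theorem is the conformal analogue of the full Payne--P\'olya--Weinberger conjecture.

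\begin{theorem}\label{thm:sphere}
For every metric $g\in[g_0]$ on $\Sp^n$ and every $k\ge1$,
\begin{equation}\label{eq:main}
\frac{\lambda_{k+1}(\Sp^n,L_g)}{\lambda_k(\Sp^n,L_g)}\le\frac{n+2}{n-2}.
\end{equation}
Equality holds if and only if $k=1$ and $g$ is round. The constant is optimal for each $k$.
\end{theorem}

The same constant governs every positive conformal class at large indices.

\begin{theorem}\label{thm:limit}
If $Y(M,[g])>0$, then $\frac{n+2}{n-2}\le\Theta_k(M,[g])<\infty$ for every $k$, and
\[
\lim_{k\to\infty}\Theta_k(M,[g])=\frac{n+2}{n-2}.
\]
\end{theorem}

For a single metric, $\lambda_{k+1}/\lambda_k\to1$ by Weyl's law. Theorem~\ref{thm:limit} is uniform over the whole conformal class, in which metrics may concentrate at arbitrarily many points and scales.

The difficulty in both theorems is that a trial function must satisfy $k$ orthogonality conditions, while the M\"obius group provides a fixed number of parameters. We give the first $k$ eigenfunctions coefficients in a Clifford module, and multiply them by a M\"obius map through Clifford multiplication. An index argument then produces all the orthogonality conditions at once. On the sphere, this multiplication mixes spherical harmonics only within blocks of two consecutive degrees, which yields the sharp constant. Theorem~\ref{thm:limit} follows from a quantitative form of the index argument, which bounds $k$ whenever the $k$-th ratio exceeds $\frac{n+2}{n-2}$ by a fixed amount.

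The orthogonality step is a higher-dimensional version of the planar winding number argument of \cite{HSZZ}. The obstruction behind it is the Bott class \cite{ABS}, and the matrices that appear are of the type studied under the name of spectral localizers, see \cite{CLL}. The use of index theory for upper bounds on eigenvalues goes back to Vafa and Witten \cite{VW}. We give a direct proof based on Stokes' theorem.

\subsection{Rigidity and consequences}

Inequality \eqref{eq:main} characterizes the conformal sphere.

\begin{theorem}\label{thm:rigidity}
If $Y(M,[g])>0$ and $(M,g)$ is not conformally diffeomorphic to $(\Sp^n,g_0)$, then $\Theta_1(M,[g])>\frac{n+2}{n-2}$.
\end{theorem}

There are also explicit upper bounds in terms of the conformal volume $V_c(M,[g])$ of Li and Yau \cite{LY}. They show that the Einstein metrics among the critical metrics of \cite{Edd26} are global conformal maximizers.

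\begin{proposition}\label{prop:volume}
Assume that $Y(M,[g])>0$ and set $\theta=nV_c(M,[g])^{2/n}/Y(M,[g])$. Then
\[
\Theta_1(M,[g])\le1+\theta,\qquad \Theta_k(M,[g])\le(1+\sqrt\theta)^2\quad\text{for all }k.
\]
If $g$ is Einstein and Clarke critical for $\mathcal R_2$, then $\Theta_1(M,[g])=\mathcal R_2(g)$.
\end{proposition}

The proof of Theorem~\ref{thm:sphere} allows weights that change sign. This gives the inequality stated for even $k$ in \cite[Theorem~1.1]{Edd25}, without the parity restriction and by an independent argument.

\begin{corollary}\label{cor:laplace}
Let $g\in[g_0]$, and let $0=\nu_0<\nu_1\le\cdots$ be the eigenvalues of $\Delta_g$ on $\Sp^n$. For every $k\ge0$,
\[
\nu_{k+1}\le\frac{n+2}{n-2}\,\nu_k+\frac{\max S_g}{n-1}.
\]
\end{corollary}

\subsection{Extension to the GJMS operators}

For a positive integer $s<n/2$, let $P_g^s$ be the GJMS operator of order $2s$ \cite{GJMS}, so that $P^1_g=L_g$. If $P_g^s$ is coercive, we define $\Theta_k^s(M,[g])$ as above, with $P^s_{\hat g}$ in place of $L_{\hat g}$. From now on we write
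\[
\kappa=\frac{n+2s}{n-2s}.
\]
Theorems~\ref{thm:sphere} and~\ref{thm:limit} are the case $s=1$ of the next result. It requires neither a maximum principle nor a simple first eigenvalue.

\begin{theorem}\label{thm:GJMS}
Let $s$ be a positive integer with $2s<n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $g\in[g_0]$ and $k\ge1$,
\[
\lambda_{k+1}(\Sp^n,P_g^s)\le\kappa\,\lambda_k(\Sp^n,P_g^s),
\]
with equality if and only if $k=1$ and $g$ is round.
\item If $P^s_g$ is coercive on $M$, then $\kappa\le\Theta_k^s(M,[g])<\infty$ for every $k$, and $\Theta_k^s(M,[g])\to\kappa$ as $k\to\infty$.
\end{enumerate}
\end{theorem}

In Euclidean space we obtain a bound that depends neither on the domain nor on the density, and that holds for fractional orders too.

\begin{corollary}\label{cor:euclid}
Let $s\in(0,n/2)$ be real, let $\Omega\subset\R^n$ be open, and let $\beta\in L^{n/2s}(\Omega)$ be real-valued and positive on a set of positive measure. The positive eigenvalues of the Dirichlet problem
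\[
\Delta_{\R^n}^su=\lambda\beta u\ \text{ in }\Omega,\qquad u\in\overline{C_c^\infty(\Omega)}\subset\dot H^s(\R^n),
\]
satisfy $\lambda_{k+1}\le\kappa\lambda_k$ for every $k\ge1$.
\end{corollary}

For example, suppose that a Schr\"odinger operator $\Delta_{\R^3}-V$ with $V\in L^{3/2}$ has $k\ge1$ negative eigenvalues. Then $\Delta_{\R^3}-5V$ has at least $k+1$. By Theorem~\ref{thm:sphere}, the factor $5$ is optimal for each $k$. For $s=1$ and $\beta\equiv1$ the corollary is weaker than Thompson's bound, so it does not settle the original Euclidean conjecture.

\subsection{Plan of the paper}

Section~\ref{sec:center} contains the index estimate and the construction of the trial functions. In Section~\ref{sec:sphere} we prove Theorem~\ref{thm:GJMS}(i) and the two corollaries. Theorem~\ref{thm:GJMS}(ii) is proved in Section~\ref{sec:general}. Section~\ref{sec:rigidity} is devoted to Theorem~\ref{thm:rigidity} and Proposition~\ref{prop:volume}.

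\section{A center of mass with Clifford coefficients}\label{sec:center}

\subsection{Weighted eigenvalues}

The differential operator $P_g^s$ is formally self-adjoint with principal part $\Delta_g^s$. We set
\[
\Q_g(u)=\int_M\langle u,P_g^su\rangle\,dv_g,\qquad \Nb(u)=\int_M\beta|u|^2\,dv_g,
\]
and use the same letters for the bilinear forms. For vector-valued functions, both forms are summed over the components. Conformal covariance reads
\begin{equation}\label{eq:cov}
\Q_{\hat g}(u)=\Q_g(wu),\qquad \hat g=w^{4/(n-2s)}g.
\end{equation}
Hence, for smooth $\beta>0$, the eigenvalues of $P^s_{\hat g}$ with $\hat g=\beta^{1/s}g$ are those of the problem $P_g^su=\lambda\beta u$.

More generally, assume that $\Q_g$ is coercive. Let $\Omega\subset M$ be open, and let $H^s_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(M)$. Let $\beta\in L^{n/2s}(\Omega)$ be positive on a set of positive measure. By the Sobolev and Rellich theorems, $\Nb$ is represented on $(H^s_0(\Omega),\Q_g)$ by a compact self-adjoint operator. Testing with disjoint bump functions at Lebesgue points where $\beta>0$ shows that this operator has infinitely many positive eigenvalues. We denote their reciprocals by $\lambda_1(\beta)\le\lambda_2(\beta)\le\cdots$, and the span of the first $k$ eigenfunctions by $V_k$. Orthogonality to $V_k$ has the same meaning for $\Q_g$ and for $\Nb$, and
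\begin{equation}\label{eq:minmax}
\Q_g(u)\le\lambda_k(\beta)\Nb(u)\quad(u\in V_k),\qquad
\Q_g(f)\ge\lambda_{k+1}(\beta)\Nb(f)\quad(f\perp V_k).
\end{equation}
In particular, $\Nb$ is a scalar product on $V_k$.

\subsection{The index estimate}

Let $\Sigma$ be the exterior algebra of $\R^N$, with its Euclidean structure. For $a\in\R^N$, let $\cl(a)$ be the sum of exterior and interior multiplication by $a$. This endomorphism of $\Sigma$ is symmetric, and
\[
\cl(a)\cl(b)+\cl(b)\cl(a)=2\langle a,b\rangle.
\]
Thus $|\cl(a)\sigma|=|a||\sigma|$. Write $\cl_i=\cl(e_i)$ for the standard basis, and $\omega=\cl_1\cdots\cl_N$. Then
\[
\omega^2=\pm1,\qquad \cl(a)\omega=(-1)^{N-1}\omega\,\cl(a).
\]

Let $V$ be a Euclidean space of dimension $k\ge1$, and let $\cl(a)$ and $\omega$ act on $V\otimes\Sigma$ through the second factor. We call an endomorphism $A$ of $V\otimes\Sigma$ \emph{admissible} if it is symmetric and $A\omega=(-1)^{N-1}\omega A$. If $A$ is admissible and $f$ is an odd function, then $f(A)$ is admissible. We denote by $\B$ the open unit ball of $\R^N$, and we use operator norms for endomorphisms.

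\begin{proposition}\label{prop:index}
Let $A(a)$, $a\in\overline\B$, be a continuous family of admissible endomorphisms, smooth in $\B$, with $A(a)=\cl(a)$ for $|a|=1$. Then $A(a)$ has a nontrivial kernel for some $a\in\B$.

Moreover, let $\rho,\delta\in(0,1)$ and $m,K\ge0$ be such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item for $\rho\le|a|\le1$, $A(a)$ has no eigenvalue in $(-\delta,\delta)$;
\item for $|a|<\rho$, $A(a)$ has at most $m$ eigenvalues in $(-\delta,\delta)$, counted with multiplicity, and $\|\partial_iA(a)\|\le K$ for all $i$.
\end{enumerate}
Then
\begin{equation}\label{eq:index}
k\le C_N\,m\,(K/\delta)^N,
\end{equation}
where $C_N$ depends only on $N$.
\end{proposition}

\begin{proof}
If every $A(a)$ were invertible, (a) and (b) would hold with $m=0$ for some $\delta$ and $K$, and \eqref{eq:index} would give $k=0$. It is therefore enough to prove \eqref{eq:index}.

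Choose $\rho_1\in(\rho,1)$ such that $\|A(a)-\cl(a/|a|)\|\le\frac12$ for $|a|\ge\rho_1$. In this shell we interpolate between $A(a)$ and $\cl(a/|a|)$ with a cutoff function. The new family, still denoted by $A$, is admissible and smooth on $\overline\B$, and has the same boundary values. It has no eigenvalue in $(-\delta/2,\delta/2)$ for $|a|\ge\rho$.

Fix a smooth odd function $f:\R\to[-1,1]$ equal to $1$ on $[\frac12,\infty)$, and set
\[
F=f(A/\delta),\qquad G=1-F^2.
\]
Since $f'$ is even and compactly supported, $f(t)=\int_\R\varphi(\xi)\xi^{-1}\sin(\xi t)\,d\xi$ for a Schwartz function $\varphi$. Hence $F$ is smooth, and Duhamel's formula gives
\begin{equation}\label{eq:dF}
\|\partial_iF\|\le\|\varphi\|_{L^1}\|\partial_iA\|/\delta.
\end{equation}
Also, $F$ is admissible and $F(a)=\cl(a)$ on $\partial\B$.

Consider the $N$-form
\[
\tr\bigl(\omega\,(dF)^N\bigr)=d\tr\bigl(\omega F(dF)^{N-1}\bigr).
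\]
By Stokes' theorem, its integral depends only on $F|_{\partial\B}$. We may thus compute it with the linear family $F_0(a)=\cl(a)$, for which $(dF_0)^N=N!\,\omega\,da_1\wedge\dots\wedge da_N$. This gives
\begin{equation}\label{eq:degree}
\Bigl|\int_\B\tr\bigl(\omega\,(dF)^N\bigr)\Bigr|=N!\,2^Nk\,|\B|.
\end{equation}

We now estimate the integrand. It is a signed sum of $N!$ traces of products
\[
X=\omega\,\partial_{i_1}F\cdots\partial_{i_N}F.
\]
We have $F\,\partial_iF+\partial_iF\,F=-\partial_iG$. Moving $F$ across $\omega$ and across the $N$ derivatives produces the total sign $(-1)^{N-1}(-1)^N=-1$. Consequently $FX+XF$ is a sum of $N$ products, each obtained from $X$ by replacing one factor $\partial_iF$ with $\pm\partial_iG$. Moreover, since $G+F^2=1$,
\begin{equation}\label{eq:trace}
\tr X=\tr(GX)+\tfrac12\tr\bigl(F(FX+XF)\bigr).
\end{equation}

On $\{|a|>\rho\}$ we have $G=0$, so that $\tr X=0$. On $\{|a|<\rho\}$, the rank of $G$ is at most $m$. Being a limit of difference quotients, $\partial_iG$ has rank at most $2m$ there. We also have $\|F\|,\|G\|\le1$ and $\|\partial_iG\|\le2\|\partial_iF\|$. The trace of an endomorphism is bounded by its rank times its norm, so \eqref{eq:trace} yields
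\[
|\tr X|\le(2N+1)\,m\,\max_i\|\partial_iF\|^N .
\]
Together with \eqref{eq:dF} and \eqref{eq:degree}, this proves \eqref{eq:index}.
\end{proof}

\subsection{The trial functions}

For $a\in\B$, the map
\begin{equation}\label{eq:gamma}
\gamma_a(x)=a+(1-|a|^2)\frac{x+a}{|x+a|^2}
\end{equation}
is a M\"obius transformation of $\R^N\cup\{\infty\}$ preserving $\Sp^{N-1}$. For $|a|=1$ we set $\gamma_a\equiv a$. Given an immersion $\iota:M\to\Sp^{N-1}$, we define for $u:M\to\Sigma$
\[
T_au=\cl(\gamma_a\circ\iota)\,u,\qquad a\in\overline\B.
\]
The operator $T_a$ preserves $H_0^s(\Omega,\Sigma)$, and $|T_au|=|u|$ pointwise. Therefore
\begin{equation}\label{eq:unitary}
\Nb(T_au)=\Nb(u)\quad\text{for every weight }\beta.
\end{equation}

Equip $V_k\otimes\Sigma$ with the scalar product $\Nb$, and let $A(a)$ be the compression of $T_a$:
\begin{equation}\label{eq:compression}
\Nb(A(a)u,v)=\Nb(T_au,v),\qquad u,v\in V_k\otimes\Sigma.
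\end{equation}
Then $A(a)=\sum_iB_i(a)\otimes\cl_i$ with symmetric $B_i(a)$, so $A(a)$ is admissible. It is smooth in $\B$ and equals $\cl(a)$ on $\partial\B$. If $a\to b\in\partial\B$, then $\gamma_a\circ\iota\to b$ outside the finite set $\iota^{-1}(-b)$. By dominated convergence, $A$ is continuous on $\overline\B$. Proposition~\ref{prop:index} now gives the following statement, which for $k=1$ and $\beta>0$ is Hersch's center of mass lemma.

\begin{proposition}\label{prop:center}
For every $k\ge1$ there exist $a\in\B$ and $0\ne u\in V_k\otimes\Sigma$ such that all components of $T_au$ are orthogonal to $V_k$. Consequently, by \eqref{eq:minmax} and \eqref{eq:unitary},
\begin{equation}\label{eq:reduction}
\frac{\lambda_{k+1}(\beta)}{\lambda_k(\beta)}
\le\frac{\Q_g(T_au)}{\lambda_k(\beta)\Nb(u)}
\le\frac{\Q_g(T_au)}{\Q_g(u)}.
\end{equation}
\end{proposition}

The last quotient can be estimated without reference to $\beta$ or $k$.

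\section{Proof of the sharp inequality and consequences}\label{sec:sphere}

\subsection{Clifford multiplication on the round sphere}

On spherical harmonics of degree $\ell$, the operator $P^s_{g_0}$ acts by
\begin{equation}\label{eq:mu}
\mu_\ell=\frac{\Gamma(\ell+\frac n2+s)}{\Gamma(\ell+\frac n2-s)},
\qquad\text{so that}\qquad
\frac{\mu_{\ell+1}}{\mu_\ell}=\frac{2\ell+n+2s}{2\ell+n-2s}.
\end{equation}
This ratio exceeds $1$, is strictly decreasing in $\ell$, and equals $\kappa$ for $\ell=0$. For real $s\in(0,n/2)$ we take \eqref{eq:mu} as the definition of $P^s_{g_0}$. The covariance \eqref{eq:cov} then still holds for conformal diffeomorphisms of the sphere, and stereographic projection identifies $\Q_{g_0}$ with the squared norm of $\dot H^s(\R^n)$. We refer to \cite{Bec,Bra} for these facts. Section~\ref{sec:center} applies to these forms without change.

\begin{proposition}\label{prop:operator}
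Let $0<s<n/2$, and let $\Xi\subset\Sp^{N-1}$ be a great $n$-sphere, with quadratic form $\Q_\Xi$. For all $a\in\B$ and $u\in H^s(\Xi,\Sigma)$,
\[
\Q_\Xi\bigl(\cl(\gamma_a)u\bigr)\le\kappa\,\Q_\Xi(u).
\]
If equality holds, then $u=w\sigma$, where $\sigma\in\Sigma$ is constant, $w>0$, and $w^{4/(n-2s)}g_0$ is a round metric of curvature one on $\Xi$.
\end{proposition}

\begin{proof}
The image $\gamma_a(\Xi)$ is a round $n$-sphere contained in $\Sp^{N-1}$. Hence $\gamma_a|_\Xi=\alpha\Psi+e$, where $\Psi$ is a conformal diffeomorphism onto the unit sphere of an $(n+1)$-dimensional subspace $E$, $e\perp E$, and $\alpha^2+|e|^2=1$. The transformation \eqref{eq:cov} commutes with multiplication operators. After transport by $\Psi$, it suffices to prove that on the unit sphere $\Sp^n\subset E$ the operator $T=\cl(\alpha x+e)$ satisfies
\[
\Q_{g_0}(Tu)\le\kappa\,\Q_{g_0}(u),
\]
with equality only if $u$ is constant.

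We use the decomposition into spherical monogenics \cite{BDS}, whose short proof we recall. Take an orthonormal basis $b_1,\dots,b_{n+1}$ of $E$, and let $D=\sum_i\cl(b_i)\partial_i$. Then
\[
D^2=\sum_i\partial_i^2,\qquad D\,\cl(x)+\cl(x)D=2\sum_ix_i\partial_i+n+1.
\]
Let $\mathcal M_\ell$ be the space of $\Sigma$-valued homogeneous polynomials of degree $\ell$ annihilated by $D$. If $v\in\mathcal M_\ell$, then $v$ is harmonic and $D(\cl(x)v)=(2\ell+n+1)v$. Thus $\cl(x)v$ is harmonic of degree $\ell+1$. Conversely, if $h$ is harmonic and homogeneous of degree $\ell\ge1$, then
\[
v'=\frac{Dh}{2\ell+n-1}\in\mathcal M_{\ell-1},\qquad h-\cl(x)v'\in\mathcal M_\ell.
\]
Finally, for $v\in\mathcal M_\ell$ and $v'\in\mathcal M_{\ell-1}$, the divergence theorem gives
\[
\int_{\Sp^n}\langle v,\cl(x)v'\rangle\,dv_{g_0}=\int_{|x|<1}\bigl(\langle Dv,v'\rangle+\langle v,Dv'\rangle\bigr)dx=0.
\]
We obtain an orthogonal decomposition
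\[
L^2(\Sp^n,\Sigma)=\bigoplus_{\ell\ge0}\mathcal B_\ell,\qquad \mathcal B_\ell=\mathcal M_\ell\oplus\cl(x)\mathcal M_\ell,
\]
and $P^s_{g_0}$ acts on the two summands of $\mathcal B_\ell$ by $\mu_\ell$ and $\mu_{\ell+1}$.

Since $\cl(x)^2=1$ on $\Sp^n$, multiplication by $\cl(x)$ preserves $\mathcal B_\ell$. So does $\cl(e)$, because it anticommutes with $D$ and with $\cl(x)$. Thus $T$ is an $L^2$-isometry of each $\mathcal B_\ell$. Writing $u=\sum u_\ell$ with $u_\ell\in\mathcal B_\ell$, we get
\[
\Q_{g_0}(Tu)\le\sum_\ell\mu_{\ell+1}\|u_\ell\|_{L^2}^2\le\kappa\sum_\ell\mu_\ell\|u_\ell\|_{L^2}^2\le\kappa\,\Q_{g_0}(u).
\]
Equality in the second step forces $u\in\mathcal B_0$. Equality in the third then forces $u\in\mathcal M_0$, that is, $u$ is constant.
\end{proof}

Take $N=n+1$ and $\iota=\operatorname{id}$. Propositions~\ref{prop:center} and~\ref{prop:operator} show that
\begin{equation}\label{eq:weighted}
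\lambda_{k+1}(\beta)\le\kappa\,\lambda_k(\beta)\qquad\text{for all }k\ge1.
\end{equation}
This holds for every real $s\in(0,n/2)$, every open set $\Omega\subset\Sp^n$, and every $\beta\in L^{n/2s}(\Omega)$ that is positive on a set of positive measure.

\subsection{Proof of Theorem~\ref{thm:GJMS}(i) and of the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:GJMS}\textup{(i)}]
Write $g=\beta^{1/s}g_0$. The inequality is \eqref{eq:weighted} with $\Omega=\Sp^n$. By \eqref{eq:mu}, it is an equality when $g$ is round and $k=1$.

Conversely, assume equality, and let $a$ and $u$ be given by Proposition~\ref{prop:center}. Then equality holds throughout \eqref{eq:reduction} and in Proposition~\ref{prop:operator}. The former gives $\Q_{g_0}(u)=\lambda_k\Nb(u)$. Since $u\in V_k\otimes\Sigma$, this implies $P^s_{g_0}u=\lambda_k\beta u$. The latter gives $u=w\sigma$ with $\sigma\neq0$ and
\[
P^s_{g_0}w=\mu_0w^{\frac{n+2s}{n-2s}}.
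\]
Hence $\lambda_k\beta=\mu_0w^{4s/(n-2s)}$, and $g$ is round. The eigenvalues of $P^s_g$ are then the numbers $\lambda_k\mu_\ell/\mu_0$. The lowest one is $\lambda_k$ and it is simple, so $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:euclid}]
Stereographic projection transforms the problem into a weighted problem on an open subset of $\Sp^n$, and preserves the $L^{n/2s}$-norm of the weight. We conclude by \eqref{eq:weighted}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:laplace}]
Let $s=1$. By \eqref{eq:cov}, inequality \eqref{eq:weighted} also holds with $g$ as background metric. Take $\beta=\nu_k+c_nS_g$. On the span of the first $k+1$ eigenfunctions of $\Delta_g$ we have $\Q_g\le\Nb$. Thus $\beta$ is positive somewhere and $\lambda_{k+1}(\beta)\le1$. It follows that $\lambda_{k+2}(\beta)\le\kappa$. Hence every $f$ in the $(k+2)$-dimensional space $V_{k+2}$ satisfies $\Q_g(f)\le\kappa\Nb(f)$, that is,
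\[
\int_{\Sp^n}|df|_g^2\,dv_g\le\int_{\Sp^n}\bigl(\kappa\nu_k+(\kappa-1)c_nS_g\bigr)f^2\,dv_g.
\]
Since $(\kappa-1)c_n=\frac1{n-1}$, the min-max principle gives the result.
\end{proof}

\section{Arbitrary conformal classes}\label{sec:general}

In this section $s$ is an integer and $P_g^s$ is coercive. By Nash's theorem and stereographic projection, $(M,g)$ embeds conformally into some $\Sp^{N-1}$. Coercivity is conformally invariant, so we may assume that $M\subset\Sp^{N-1}$ carries the induced metric and that $\iota$ is the inclusion.

We write $\Q=\Q_g$, so that $\Q^{1/2}$ is a norm equivalent to the $H^s$-norm. The constants $C$ depend only on $s$ and on the embedded manifold $M$. All radii are smaller than $1$ and than half the injectivity radius of $M$.

\subsection{Localization}

After integration by parts,
\begin{equation}\label{eq:form}
\Q(u)=\sum_{i,j\le s}\int_M b_{ij}(\nabla^iu,\nabla^ju)\,dv_g,
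\end{equation}
where the $b_{ij}$ are smooth tensors acting in the same way on each component of $u$. Fix $p\in M$ and let $d=d_g(p,\cdot)$. Since $2s<n$, the Hardy--Rellich inequalities give
\begin{equation}\label{eq:hardy}
\int_Md^{-2j}|\nabla^iu|^2\,dv_g\le C\Q(u),\qquad i+j\le s.
\end{equation}
By the Leibniz rule, it follows that for a smooth matrix-valued function $\Phi$,
\begin{equation}\label{eq:multiplier}
|\nabla^j\Phi|\le\eta\,d^{-j}\ \text{ on }\operatorname{supp}u\ \text{ for }0\le j\le s
\quad\Longrightarrow\quad \Q(\Phi u)\le C\eta^2\Q(u).
\end{equation}

\begin{lemma}\label{lem:cutoff}
Given $\eps,r>0$, there is $r'\in(0,r)$ with the following property. For every $p\in M$ there are smooth functions $\chi,\bar\chi\geq0$ with $\chi^2+\bar\chi^2=1$, $\chi=1$ on $B(p,r')$ and $\operatorname{supp}\chi\subset B(p,r)$, such that for all $u\in H^s$,
\[
e^{-\eps}\Q(u)\le\Q(\chi u)+\Q(\bar\chi u)\le e^\eps\Q(u).
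\]
\end{lemma}

\begin{proof}
Fix a smooth function $\vartheta:\R\to[0,\frac\pi2]$ equal to $0$ on $(-\infty,-2]$ and to $\frac\pi2$ on $[-1,\infty)$. For $\tau\ge1$, let $\chi$ and $\bar\chi$ be the cosine and the sine of $\vartheta(\tau^{-1}\log(d/r))$, and let $r'=re^{-2\tau}$. Then
\[
|\nabla^j\chi|+|\nabla^j\bar\chi|\le C\tau^{-1}d^{-j},\qquad1\le j\le s.
\]
Expand $\Q(\chi u)+\Q(\bar\chi u)$ using \eqref{eq:form}. The terms with no derivative on the cutoffs add up to $\Q(u)$. By \eqref{eq:hardy}, the others are bounded by $C\tau^{-1}\Q(u)$. It remains to take $\tau$ large.
\end{proof}

Let $\Xi_p$ be the great $n$-sphere tangent to $M$ at $p$, and let
\[
J_p=\exp_p^{\Xi_p}\circ(\exp_p^M)^{-1}:B(p,r)\longrightarrow\Xi_p.
\]
Given $\eps>0$, for all small $r$ and all $p\in M$ we have
\begin{equation}\label{eq:transplant}
e^{-\eps}\Q(v)\le\Q_{\Xi_p}(v\circ J_p^{-1})\le e^\eps\Q(v)\qquad\text{if }\operatorname{supp}v\subset B(p,r).
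\end{equation}
Indeed, in normal coordinates both forms differ from $\|v\|^2_{\dot H^s(\R^n)}$ by at most $Cr\|v\|^2_{\dot H^s(\R^n)}$. The leading coefficients are Euclidean up to $O(r)$, and the lower-order terms gain a factor $r$ from the Poincar\'e inequality.

\subsection{Energy of the trial functions}

For $|a|$ close to $1$, the map $\gamma_a$ is almost constant on $M$ outside a small ball, and inside that ball $M$ is close to a great sphere.

\begin{lemma}\label{lem:boundary}
For every $\kappa'>\kappa$ there is $\rho\in(0,1)$ such that
\[
\Q(T_au)\le\kappa'\Q(u)\qquad\text{for }\rho\le|a|\le1\text{ and }u\in H^s(M,\Sigma).
\]
\end{lemma}

\begin{proof}
The case $|a|=1$ is trivial, so let $t=1-|a|>0$. Fix $\eps>0$ with $e^{4\eps}\kappa<\kappa'$. Let $p\in M$ be a point closest to $-a$ in $\R^N$. For $x\in M$ we have $|x-p|\le|x+a|+|p+a|\le2|x+a|$. Since $M$ is embedded, there is $c_0>0$ depending only on $M$ such that
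\begin{equation}\label{eq:distance}
|x+a|\ge c_0\,d(x).
\end{equation}
By \eqref{eq:gamma}, the Euclidean derivatives of $\gamma_a$ satisfy
\begin{equation}\label{eq:dgamma}
|\partial^j(\gamma_a-a)(z)|\le Ct\,|z+a|^{-j-1},\qquad z\ne-a,\quad 0\le j\le s+1.
\end{equation}

The $\R^N$-valued function $h(x)=J_p(x)-x$ vanishes to second order at $p$, so $|\nabla^jh|\le Cd^{2-j}$ for $0\le j\le s$. Choose $r$, independently of $a$, so that \eqref{eq:transplant} holds and $|h|\le c_0d/2$ on $B(p,r)$. Let $r',\chi,\bar\chi$ be given by Lemma~\ref{lem:cutoff}.

On the support of $\bar\chi$, inequalities \eqref{eq:distance} and \eqref{eq:dgamma} give $|\nabla^j(\gamma_a-a)|\le C(t/r')d^{-j}$. Since $\Q(\cl(a)v)=|a|^2\Q(v)$, we deduce from \eqref{eq:multiplier} that
\begin{equation}\label{eq:outer}
\Q(T_a\bar\chi u)^{1/2}\le(1+Ct/r')\,\Q(\bar\chi u)^{1/2}.
\end{equation}

On $B(p,r)$ we write
\[
\gamma_a(J_p(x))-\gamma_a(x)=\int_0^1\partial\gamma_a\bigl(x+\tau h(x)\bigr)\,h(x)\,d\tau.
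\]
Here $|x+\tau h(x)+a|\ge c_0d(x)/2$. By \eqref{eq:dgamma}, the derivatives of order $i\le s$ of the first factor are bounded by $Ct\,d^{-2-i}$. The bounds on $h$ then give
\[
|\nabla^j(\gamma_a\circ J_p-\gamma_a)|\le Ct\,d^{-j},\qquad0\le j\le s.
\]
On the other hand, Proposition~\ref{prop:operator} on $\Xi_p$ and two applications of \eqref{eq:transplant} show that
\[
\Q\bigl(\cl(\gamma_a\circ J_p)\chi u\bigr)\le e^{2\eps}\kappa\,\Q(\chi u).
\]
Using \eqref{eq:multiplier} again, we obtain
\begin{equation}\label{eq:inner}
\Q(T_a\chi u)^{1/2}\le(e^\eps\sqrt\kappa+Ct)\,\Q(\chi u)^{1/2}.
\end{equation}

We combine \eqref{eq:outer} and \eqref{eq:inner} with Lemma~\ref{lem:cutoff}, applied to $T_au$ and to $u$. This yields
\[
\Q(T_au)\le e^{2\eps}\bigl(e^\eps\sqrt\kappa+Ct/r'\bigr)^2\Q(u).
\]
Since $r'$ does not depend on $a$, the lemma follows for $t$ small.
\end{proof}

For the other parameters $a$, the spherical bound can fail only in finitely many directions.

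\begin{lemma}\label{lem:interior}
Let $\rho<1$. The operators $T_a$, $|a|\le\rho$, are uniformly bounded on $H^s(M,\Sigma)$. Moreover, there is a subspace $Z\subset H^s(M,\Sigma)$ of finite codimension such that
\[
\Q(T_au)\le\kappa\,\Q(u)\qquad\text{for }|a|\le\rho\text{ and }u\in Z.
\]
\end{lemma}

\begin{proof}
The matrices $\cl(\gamma_a)$ are orthogonal at each point, and their derivatives are bounded uniformly for $|a|\le\rho$. By \eqref{eq:form} and the Leibniz rule,
\[
|\Q(T_au)-\Q(u)|\le C_\rho\|u\|_{H^s}\|u\|_{H^{s-1}}.
\]
This proves the first assertion. Let $Z$ consist of the maps whose components are $L^2(M,g)$-orthogonal to the first $l$ eigenfunctions of $\Delta_g$. As $l\to\infty$, the quotient $\|u\|_{H^{s-1}}/\|u\|_{H^s}$ tends to zero uniformly on $Z$. For $l$ large, the error term is therefore at most $(\kappa-1)\Q(u)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:GJMS}(ii)}

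\begin{proof}[Proof of the upper bounds]
By Lemmas~\ref{lem:boundary} and~\ref{lem:interior}, the quotient $\Q(T_au)/\Q(u)$ is bounded independently of $a$ and $u$. Hence $\Theta_k^s(M,[g])<\infty$ by \eqref{eq:reduction}.

Now fix $\kappa''>\kappa'>\kappa$, and let $\rho$ and $Z$ be given by these two lemmas. Suppose that a smooth weight $\beta>0$ and an index $k$ satisfy
\[
\lambda_{k+1}(\beta)\ge\kappa''\lambda_k(\beta).
\]
We will bound $k$ independently of $\beta$.

Let $A(a)$ be the family \eqref{eq:compression}, and let $u\in V_k\otimes\Sigma$. The components of $f=T_au-A(a)u$ are orthogonal to $V_k$. By \eqref{eq:minmax} and \eqref{eq:unitary},
\[
\Q(T_au)\ge\Q(f)\ge\lambda_{k+1}(\beta)\bigl(\Nb(u)-\Nb(A(a)u)\bigr).
\]
If $|a|\ge\rho$, or if $u\in Z$, we also have
\[
\Q(T_au)\le\kappa'\Q(u)\le\kappa'\lambda_k(\beta)\Nb(u).
\]
In both cases it follows that
\[
\Nb(A(a)u)\ge\delta^2\Nb(u),\qquad\delta=\sqrt{1-\kappa'/\kappa''}.
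\]
Thus $A(a)$ has no eigenvalue in $(-\delta,\delta)$ when $|a|\ge\rho$. When $|a|<\rho$, the sum of the eigenspaces with eigenvalue in $(-\delta,\delta)$ meets $Z$ only at $0$. Its dimension is therefore at most $m=\operatorname{codim}Z$. Finally, $\partial_iA$ is the compression of a multiplication operator on $L^2(\beta\,dv_g)$, so for $|a|<\rho$,
\[
\|\partial_iA(a)\|\le K:=\max\bigl\{|\partial_{b_j}\gamma_b(x)|:\ |b|\le\rho,\ x\in\Sp^{N-1},\ 1\le j\le N\bigr\}.
\]

Proposition~\ref{prop:index} gives $k\le k_0:=C_Nm(K/\delta)^N$, and $k_0$ depends neither on $\beta$ nor on $k$. Hence $\Theta_k^s(M,[g])\le\kappa''$ for all $k>k_0$. Since $\kappa''>\kappa$ was arbitrary,
\[
\limsup_{k\to\infty}\Theta^s_k(M,[g])\le\kappa.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound]
We concentrate the weight in $k$ round bubbles. Fix $k$, $\eps>0$ and distinct points $p_1,\dots,p_k$. Choose $r$ so small that the balls $B(p_i,r)$ are disjoint and \eqref{eq:transplant} holds. We identify each ball with its image in $\Xi_i=\Xi_{p_i}$. Let $r'$ and $\chi_i$ be given by Lemma~\ref{lem:cutoff}. Applying that lemma at the $k$ points in turn, and then \eqref{eq:transplant}, we obtain
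\begin{equation}\label{eq:split}
\Q(u)\ge e^{-(k+1)\eps}\sum_{i=1}^k\Q_{\Xi_i}(\chi_iu).
\end{equation}

Next, apply Lemma~\ref{lem:cutoff} on the round sphere to the constant function $1$, with $\eps/2$ and a small radius. This gives a nonzero function $\bar\chi$ that vanishes near a point and has Rayleigh quotient at most $e^\eps\mu_0$. A conformal diffeomorphism moves its support into any given ball. Hence there are a weight $\beta_i>0$ on $\Xi_i$, for which $\beta_i^{1/s}g_0$ is round of curvature one, and $0\ne\varphi_i\in C_c^\infty(B(p_i,r'))$ such that
\[
\Q_{\Xi_i}(\varphi_i)\le e^\eps\mu_0\int_{\Xi_i}\beta_i\varphi_i^2\,dv_{g_0}.
\]
Choose $\zeta_i\in C_c^\infty(B(p_i,r'))$ with $0\le\zeta_i\le1$ and $\zeta_i=1$ on $\operatorname{supp}\varphi_i$. For $\eta>0$, define a smooth positive weight $\beta$ on $M$ by
\[
\beta\,dv_g=\eta\,dv_g+\sum_{i=1}^k\zeta_i\beta_i\,dv_{g_0}.
\]
The functions $\varphi_i$ have disjoint supports, so $\lambda_k(\beta)\le e^{2\eps}\mu_0$.

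Now impose on $u$ the $k$ linear conditions that $\chi_iu$ be orthogonal to the first eigenfunction of the weight $\beta_i$ on $\Xi_i$. Then
\[
\Q_{\Xi_i}(\chi_iu)\ge\mu_1\int_{\Xi_i}\beta_i\chi_i^2u^2\,dv_{g_0}\ge\mu_1\int_{\Xi_i}\zeta_i\beta_iu^2\,dv_{g_0}.
\]
By \eqref{eq:split} and coercivity, $\Nb(u)\le(e^{(k+1)\eps}\mu_1^{-1}+C\eta)\Q(u)$. Thus
\[
\lambda_{k+1}(\beta)\ge\bigl(e^{(k+1)\eps}\mu_1^{-1}+C\eta\bigr)^{-1}.
\]
Letting $\eta$ and $\eps$ tend to zero, we get $\Theta_k^s(M,[g])\ge\mu_1/\mu_0=\kappa$.
\end{proof}

This completes the proof of Theorem~\ref{thm:GJMS}, and hence of Theorems~\ref{thm:sphere} and~\ref{thm:limit}.

\section{Rigidity and maximizers for the conformal Laplacian}\label{sec:rigidity}

In this section $s=1$ and $q=\frac{2n}{n-2}$, so that $\kappa=q-1$. We write $Y=Y(M,[g])>0$.

\subsection{Proof of Theorem~\ref{thm:rigidity}}

We use the second variation at an extremal function of a Sobolev inequality. Petrides \cite{Pet} used such extremals to prove rigidity for the first conformal eigenvalue of the Laplace--Beltrami operator. We need three classical results of Aubin and Schoen \cite{Aub,Sch}, see also \cite{LP}. Let $Y_0=Y(\Sp^n,[g_0])$.
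\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $(M,g)$ is not conformally diffeomorphic to the round sphere, then $Y<Y_0$.
\item For every $Y''<Y_0$ there is $C$ such that $Y''\|u\|_{L^q}^2\le\|du\|_{L^2}^2+C\|u\|^2_{L^2}$ on $H^1(M)$.
\item If $h>0$ is smooth and the infimum of $\int_M(|du|^2+hu^2)\,dv_g$ under the constraint $\|u\|_{L^q}=1$ is smaller than $Y_0$, then it is attained by a smooth positive function.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
We may choose $g$ in its conformal class with $S_g>0$. For $\eps>0$, let
\[
Y_\eps=\inf\bigl\{\Q_g(u)+\eps\|u\|_{L^2}^2:\ \|u\|_{L^q}=1\bigr\}.
\]
Then $Y\le Y_\eps\le Y+\eps\Vol(M,g)^{2/n}$. By (1), there are $\eps_0>0$ and $Y'<Y_0$ such that $Y_\eps\le Y'$ for $\eps\le\eps_0$. For such $\eps$, (3) gives a smooth minimizer $u_\eps>0$, and
\begin{equation}\label{eq:EL}
L_gu_\eps=\beta_\eps u_\eps,\qquad\beta_\eps=Y_\eps u_\eps^{q-2}-\eps.
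\end{equation}

We first show that $\beta_\eps>0$ for small $\eps$. Since $\|du_\eps\|_{L^2}^2\le Y'$, inequality (2) with $Y''\in(Y',Y_0)$ bounds $\|u_\eps\|_{L^2}$ from below, uniformly in $\eps$. As $\|u_\eps\|_{L^q}=1$, H\"older's inequality then gives uniform positive lower bounds for $\|u_\eps\|_{L^1}$ and for $\int_Mu_\eps^{q-1}dv_g$. Moreover,
\[
(L_g+\eps_0)u_\eps\ge Yu_\eps^{q-1},
\]
and the Green function of $L_g+\eps_0$ is bounded below by a positive constant. Hence $\min u_\eps$ is bounded away from zero uniformly in $\eps$. We can thus fix $\eps>0$ with $\beta_\eps>0$. Since $u_\eps>0$, equation \eqref{eq:EL} shows that $\lambda_1(\beta_\eps)=1$.

If $\int_Mu_\eps^{q-1}v\,dv_g=0$, the second variation at the minimizer $u_\eps$ gives
\[
\Q_g(v)+\eps\int_Mv^2\,dv_g\ge(q-1)Y_\eps\int_Mu_\eps^{q-2}v^2\,dv_g=(q-1)\int_M(\beta_\eps+\eps)v^2\,dv_g.
\]
This holds on a subspace of codimension one. Therefore
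\[
\mathcal R_2(\beta_\eps g)=\lambda_2(\beta_\eps)\ge q-1+\frac{(q-2)\eps}{\max\beta_\eps}>\frac{n+2}{n-2}.\qedhere
\]
\end{proof}

\subsection{Conformal volume and Einstein critical metrics}

For a conformal immersion $\iota:M\to\Sp^{N-1}$, let
\[
V_c(\iota)=\sup_{a\in\B}\Vol\bigl(M,(\gamma_a\circ\iota)^*g_0\bigr).
\]
The conformal volume $V_c(M,[g])$ is the infimum of $V_c(\iota)$ over all $N$ and $\iota$.

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
We may assume that $S_g>0$. Fix $\iota$, and set $\phi=\gamma_a\circ\iota$ and $\theta_\iota=nV_c(\iota)^{2/n}/Y$. As in \cite{Edd25}, H\"older's inequality and the definition of $Y$ give
\begin{equation}\label{eq:holder}
\int_M|d\phi|_g^2f^2\,dv_g\le n\Vol(M,\phi^*g_0)^{2/n}\|f\|_{L^q}^2\le\theta_\iota\,\Q_g(f).
\end{equation}
For $\Sigma$-valued $u$ we have $d(T_au)=\cl(\phi)du+\cl(d\phi)u$ and $|\cl(d\phi)u|=|d\phi||u|$. By the triangle inequality and \eqref{eq:holder}, applied to each component,
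\[
\Q_g(T_au)^{1/2}\le(1+\sqrt{\theta_\iota})\,\Q_g(u)^{1/2}.
\]
If $k=1$, the function $u$ in \eqref{eq:reduction} has the form $f\sigma$ with $|\sigma|=1$. The vectors $\cl_i\sigma$ are orthonormal and $|\phi|=1$, so
\[
\Q_g(T_au)=\sum_i\Q_g(\phi_if)=\Q_g(f)+\int_M|d\phi|_g^2f^2\,dv_g\le(1+\theta_\iota)\Q_g(u).
\]
Both bounds now follow from \eqref{eq:reduction} by taking the infimum over $\iota$.

Assume next that $g$ is Einstein and Clarke critical. The first eigenfunction of $L_g$ is then constant. By \cite[Theorem~1.1]{Edd26}, there is a harmonic map $\psi$ from $(M,g)$ to a unit sphere, whose components are second eigenfunctions of $L_g$, such that
\[
\psi^*g_0=c_n(\mathcal R_2(g)-1)\operatorname{Ric}_g.
\]
After rescaling $g$, the map $\psi$ is a minimal isometric immersion. Then $\Delta_g\psi=n\psi$ and
\[
\mathcal R_2(g)=1+\frac n{c_nS_g}.
\]
A minimal immersion into a sphere maximizes the volume among its M\"obius images \cite{EI}, so $V_c(\psi)=\Vol(M,g)$. By Obata's theorem \cite{Oba} and the solution of the Yamabe problem, an Einstein metric realizes the Yamabe constant, so $Y=c_nS_g\Vol(M,g)^{2/n}$. Thus
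\[
\Theta_1(M,[g])\le1+\theta_\psi=\mathcal R_2(g),
\]
and the reverse inequality holds by definition.
\end{proof}

For example, the last argument applies to the standard metric of $\mathbb{RP}^n$ and the Veronese immersion, and gives
\[
\Theta_1(\mathbb{RP}^n,[g_0])=1+\frac{8(n+1)}{n(n-2)}.
\]
On $\mathbb{RP}^3$ the best constant is thus $35/3$ for the first ratio, and it tends to $5$ as $k\to\infty$.

\end{document}
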